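\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\M{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\bd{\mathbf{d}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}

\title{Ranks of Quadratic Twists and Isogenies of Elliptic Curves}
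\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider whether an elliptic curve over $\Q$ is determined up to
isogeny by its Mordell--Weil ranks over quadratic fields. We prove that
it is whenever its isogeny class contains a curve with three rational
points of order two. More precisely, let $E$ be such a curve and let $A$
be any elliptic curve over $\Q$ not isogenous to $E$. For infinitely many
squarefree integers $d$, the twist $E^d$ has positive rank and the twist
$A^d$ has finite $2^\infty$-Selmer group. No hypothesis is made on root
numbers, on Tate--Shafarevich groups, or on congruences between the two
curves. It follows that the set of vanishing central values
$L(E^d,1)$ also determines the isogeny class of $E$.
\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$. A question of Zarhin asks
whether the Mordell--Weil ranks of an abelian variety over all finite
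extensions of the ground field determine it up to isogeny; see
\cite{chiu,companion}. Kisilevsky \cite{kisilevsky} studied the sharper
problem in which only quadratic fields are allowed. We solve the sharper
problem for every $E$ with three rational points of order two, the curve
compared with $E$ being arbitrary. We do not solve it for all $E$.

Write $E^d$ for the quadratic twist of $E$ by $d$. For squarefree
$d\ne1$ we have
\begin{equation}\label{ranksum}
\rank E(\Q(\sqrt d))=\rank E(\Q)+\rank E^d(\Q),
\end{equation}
so the problem concerns the ranks in two families of twists.

\begin{question}\label{mainquestion}
Let $E$ and $A$ be elliptic curves over $\Q$ with
$\rank E(L)=\rank A(L)$ for every quadratic field $L$.
Must $E$ and $A$ be isogenous over $\Q$?
\end{question}

The parities of the ranks already carry some information.

\begin{thm}[Kisilevsky \cite{kisilevsky}]
If the analytic ranks of $E$ and $A$ have the same parity over every
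quadratic field, then the conductors of $E$ and $A$ agree up to squares.
The same holds for Mordell--Weil ranks, provided the $2$-primary parts
of the Tate--Shafarevich groups are finite.
\end{thm}

There are two difficulties in going beyond parity. Suppose that $E^d$
and $A^d$ have the same root number for every $d$. Then their ranks
agree for a set of $d$ of density one, by Smith's theorem \cite{smith}
and the $2$-converse theorem \cite{openai}. Thus one has to work in a
thin set of twists. Moreover, Mazur and Rubin \cite{companion} found
non-isogenous curves whose twists all have isomorphic $2$-Selmer groups.
Thus a $2$-descent need not separate the two curves.

\begin{defn}
An elliptic curve over $\Q$ is \emph{$2$-split} if it is isogenous over
$\Q$ to a curve all of whose $2$-torsion points are rational.
\end{defn}

Our main result separates a $2$-split curve from every curve outside its
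isogeny class.

\begin{thm}\label{mainthm}
Let $E/\Q$ be a $2$-split elliptic curve, and let $A/\Q$ be an elliptic
curve that is not isogenous to $E$ over $\Q$. There are infinitely many
squarefree integers $d$ such that
$$
\rank E^d(\Q)\geq1
\qquad\text{and}\qquad
\Sel_{2^\infty}(A^d/\Q)\text{ is finite}.
$$
In particular, $\rank A^d(\Q)=0$ for these $d$.
\end{thm}

Put
$$
\cR(E):=\{d\in\Z\text{ squarefree}:\rank E^d(\Q)>0\}.
$$
Theorem~\ref{mainthm} gives the following positive answer to
Question~\ref{mainquestion} for $2$-split curves.

\begin{thm}\label{mainthm,criterion}
Let $E$ and $A$ be elliptic curves over $\Q$, with $E$ $2$-split.
The following are equivalent:
\begin{enumerate}
\item $E$ and $A$ are isogenous over $\Q$;
\item $\rank E(L)=\rank A(L)$ for all but finitely many quadratic
fields $L$;
\item $\cR(E)\setminus\cR(A)$ is finite.
\end{enumerate}
\end{thm}

For example, if $A^d$ has positive rank whenever $|d|$ is a congruent
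number, then $A$ is isogenous to $y^2=x^3-x$.

Question~\ref{mainquestion} remains open when neither curve is
$2$-split. We obtain points by twisting $E$ by the values of a binary
quartic form, and we need its irreducible factors to take essentially
prime values. For a $2$-split curve these factors can be taken to be
linear. See \cite{aw} for recent progress when one factor is quadratic.

The proof builds on several known methods. Choosing prime values of
polynomials in order to control a descent is Swinnerton-Dyer's method;
see \cite{ssd} for its application to two curves at once. Harpaz,
Skorobogatov and Wittenberg \cite{hsw} used linear equations in primes as
a substitute for Schinzel's hypothesis. Koymans and Pagano \cite{kp}
combined such results with $2$-descent to control the ranks of the twists
that we use, and Zywina \cite{zywina} used polynomial progressions of
primes for a similar purpose. We lower Selmer ranks one prime at a time,
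as in Mazur and Rubin \cite{h10}.

Section~\ref{prelimsection} collects the tools. In
Section~\ref{silentsection} we treat the curves $A$ that are not
$2$-split. For these, a positive proportion of primes have no effect on
a suitable descent, and the methods above suffice.

The main case, in which $A$ is also $2$-split, occupies
Section~\ref{splitsection}. Here a congruence modulo a power of $2$ may
carry the point on $E^d$ into the Selmer group of $A^d$, as in the theory
of visibility \cite{cm}. We choose the two Tate lattices so that a single
homomorphism accounts for this (Lemmas~\ref{lattices}
and~\ref{homs}). We then place a second class in the Selmer group and
show, by reciprocity at the level where the congruence breaks down, that
it is not infinitely divisible. This amounts to evaluating a
Cassels--Tate pairing, a tool that Harpaz \cite{harpaz} brought into
Swinnerton-Dyer's method. Our argument needs no bound on the depth of the
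congruence. Section~\ref{Lsection} gives an application to central
$L$-values.

We write $G=\Gal(\overline\Q/\Q)$, and all isogenies are defined over
$\Q$. The $\Z_2$-corank of $\Sel_{2^\infty}(A/\Q)$ is denoted by $s(A)$.
We identify $A^d[2]$ with $A[2]$. Hilbert symbols $(\ ,\ )_v$, Legendre
symbols $[a/p]$, and the Weil pairing $\langle\ ,\ \rangle$ on $A[2]$
take values in $\F_2$, and dimensions are over $\F_2$. For a field $F$ of
characteristic zero and a finite $\F_2$-vector space $N$ with trivial
Galois action, we identify
$$
H^1(F,N)=\Hom(G_F,N)=F^\times/F^{\times2}\otimes N.
$$

\section{Local conditions and prime values}\label{prelimsection}

\subsection{Preliminary lemmas}

We recall some standard facts; see \cite[Chapter~I]{milne}. Since the
Cassels--Tate pairing is alternating,
\begin{equation}\label{cassels}
\dim\Sel_2(A)-\dim A(\Q)[2]-s(A)\quad\text{is even and nonnegative}.
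\end{equation}
For every $n\geq1$, the image of $\Sel_{2^n}(A)\to\Sel_2(A)$ has
dimension at least $\dim A(\Q)[2]+s(A)$. The Kummer image in
$H^1(\Q_v,A[2^n])$ is its own annihilator under the local pairing. At an
odd prime of good reduction it is the unramified subgroup. The local
pairings of two global classes sum to zero; we refer to this as
\emph{reciprocity}.

For an odd prime $p$ and $c\in\Hom(G_{\Q_p},N)$, let $\res_pc\in N$ be
the value of $c$ on a generator of tame inertia. If $N$ and $N'$ are
paired into $\F_2$ and $c$ is unramified, then
\begin{equation}\label{tame}
\inv_p(c\cup c')=\langle c(\Frob_p),\res_pc'\rangle
\qquad\bigl(c'\in H^1(\Q_p,N')\bigr).
\end{equation}

Let $\Sigma$ be a finite set of places containing $2$ and $\infty$, and
let $L_v\subseteq\Q_v^\times/\Q_v^{\times2}$ be subspaces for
$v\in\Sigma$. Write $H(L)$ for the group of global square classes that
are unramified outside $\Sigma$ and lie in $L_v$ for $v\in\Sigma$. The
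Greenberg--Wiles formula \cite[(8.7.9)]{nsw} reads
\begin{equation}\label{gw}
\dim H(L)-\dim H(L^\perp)=\sum_{v\in\Sigma}(\dim L_v-1).
\end{equation}

\begin{lem}\label{ramified}
Let $p$ be an odd prime of good reduction for $A$, and let
$d\in\Q_p^\times$ have odd valuation. Then $A^d(\Q_p)$ is the direct sum
of $A(\Q_p)[2]$ and a $2$-divisible group.
\end{lem}

\begin{proof}
The group $A^d(\Q_p)$ has a pro-$p$ subgroup of finite index, so it is
the direct sum of its $2$-primary torsion and a $2$-divisible group. Some
element of inertia acts on $A^d[2^\infty]$ by $-1$. Hence the rational
$2$-primary torsion is killed by $2$.
\end{proof}

For the rest of this subsection, let $S$ be a finite set of places
containing $2$, $\infty$, and the primes of bad reduction for $A$.

\begin{lem}\label{parity}
Suppose that a square class $d_v$ is given for each finite $v\in S$.
There is a sign $d_\infty$ such that $s(A^d)$ is even for every
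$d\in\Q^\times$ with square class $d_v$ at all $v\in S$.
\end{lem}

\begin{proof}
By \cite{monsky} or \cite[Theorem~1.4]{dd}, $(-1)^{s(A^d)}$ is the root
number of $A^d$. For $p\notin S$, the local root number $w_p(A^d)$ is
$(-1)^{(-1,d)_p}$. Hilbert reciprocity therefore gives
$$
(-1)^{s(A^d)}=\prod_{v\in S}w_v(A^d)(-1)^{(-1,d)_v}.
$$
Since $w_\infty=-1$ for every elliptic curve, changing $d_\infty$ alone
changes the sign of the right-hand side.
\end{proof}

\begin{defn}
A \emph{twisting datum} is a family $\bd=(d_v)_{v\in\Sigma}$ of classes
$d_v\in\Q_v^\times/\Q_v^{\times2}$, where $\Sigma\supseteq S$ is finite
and $d_p$ has odd valuation for $p\in\Sigma\setminus S$.
To \emph{adjoin} a prime $p\notin\Sigma$ is to add it to $\Sigma$, with
either choice of $d_p$.
\end{defn}

By Dirichlet's theorem, any prescribed square classes at the places of
$\Sigma$ are those of a $\Sigma$-unit times a single prime outside
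$\Sigma$, and this prime may be taken arbitrarily large.

\subsection{Twists with a rational point}\label{pointsubsection}

Ranks and Selmer coranks of twists are isogeny invariants. In proving
Theorem~\ref{mainthm}, we may therefore assume that
$$
E:\ y^2=(x-\theta_1)(x-\theta_2)(x-\theta_3),
$$
where the $\theta_i$ are distinct nonzero integers. Put $T_0=O$ and
$T_i=(\theta_i,0)$, and set
$$
\ell_0=Y,\qquad \ell_i=X-\theta_iY\quad(i=1,2,3),\qquad
D=\ell_0\ell_1\ell_2\ell_3.
$$
If $(X,Y)\in F^2$ and $D\ne0$, then $P(X,Y)=(X/Y,1/Y^2)$ is an
$F$-point of the twist $E^D:Dy^2=\prod_i(x-\theta_i)$.

\begin{lem}\label{point}
The Kummer class of $P(X,Y)$ in $H^1(F,E[2])$ is
$\sum_{i=1}^3\ell_i\otimes T_i$. If $F=\Q$, then $P(X,Y)$ has infinite
order unless $D$ belongs to one of finitely many square classes.
\end{lem}

\begin{proof}
On the model $y^2=\prod_i(x-D\theta_i)$ the point has abscissa $DX/Y$.
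By \cite[Proposition~X.1.4]{silverman}, its Kummer class pairs with $T_i$
to give $D\ell_i/\ell_0$. Modulo squares this is $\ell_j\ell_k$, where
$\{i,j,k\}=\{1,2,3\}$. This proves the formula.

If $D$ is not a square, then $P(X,Y)$ corresponds to a point of $E$ with
field of definition $\Q(\sqrt D)$. By Northcott's theorem, $E$ has only
finitely many torsion points of degree two.
\end{proof}

\subsection{Prime values}

We use two theorems on patterns in the primes.

\begin{thm}[Tao--Ziegler \cite{tz}]\label{tzthm}
Let $\cP$ be a set of positive relative upper density in the primes, and
let $f_1,\dots,f_r\in\Z[t]$ vanish at $0$. There are integers $X$ and
$t>0$ such that $X+f_i(t)\in\cP$ for every $i$.
\end{thm}

\begin{thm}[Green--Tao--Ziegler \cite{gt1,gt2,gtz}]\label{gtzthm}
Let $\psi_1,\dots,\psi_r:\Z^2\to\Z$ be affine-linear functions whose
linear parts are pairwise independent and positive on a nonempty open
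convex cone $C\subseteq\R^2$. Suppose that no prime divides all values of
$\psi_1\cdots\psi_r$. Then, for large $B$, there are
$\gg B^2/(\log B)^r$ points of $C\cap\Z^2\cap[-B,B]^2$ at which every
$\psi_i$ is prime.
\end{thm}

\begin{lem}\label{fourprimes}
Let $\cP$ be a set of primes of positive density, let $\Sigma$ be a
finite set of places, and let $d_0$ be a squarefree integer. There are
infinitely many $d\in\cR(E)$ of the form $d_0q_0q_1q_2q_3$, where the
$q_i\in\cP$ are distinct and $q_0q_1q_2q_3$ is a square in $\Q_v$ for
all $v\in\Sigma$.
\end{lem}

\begin{proof}
After passing to a subset of positive upper density, we may assume that
the primes in $\cP$ do not divide $d_0$ and all have the same square
class at each $v\in\Sigma$. Fix $q_0\in\cP$. Apply Theorem~\ref{tzthm} to
the polynomials $-\theta_id_0q_0t^2$ and to the primes of $\cP$ beyond
any given bound. With $Y=d_0q_0t^2$, we obtain distinct large primes
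$q_i=\ell_i(X,Y)\in\cP$ for $i=1,2,3$. Then $D=d_0q_0q_1q_2q_3t^2$, and
Lemma~\ref{point} applies.
\end{proof}

The next consequence of Theorem~\ref{gtzthm} is essentially the one used
in \cite{hsw}.

\begin{lem}\label{linearprimes}
Let $L_1,\dots,L_r\in\Z[X,Y]$ be pairwise independent primitive linear
forms, and let $\Pi$ be a finite set of primes containing all $p\leq r$.
Let $\Omega_p\subseteq\Q_p^2$ be nonempty open sets for $p\in\Pi$, and
let $\Omega_\infty\subseteq\R^2$ be a nonempty open cone. There is a pair
$(X,Y)$ of $\Pi$-integers lying in all these sets such that each
$L_i(X,Y)$ is a $\Pi$-unit times a prime. These primes can be taken
distinct and arbitrarily large.
\end{lem}

\begin{proof}
Shrink the sets so that each $L_i$ has constant finite valuation on
$\Omega_p$ and constant sign on $\Omega_\infty$. After scaling by a
positive $\Pi$-unit, we may assume that $w_0+N\Z_p^2\subseteq\Omega_p$
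for all $p\in\Pi$, where $w_0\in\Z^2$ and $N$ is a positive integer
supported on $\Pi$. Write
$$
L_i(w_0+Nw)=c_i\psi_i(w),
$$
where $c_i$ is the $\Pi$-unit with the prescribed sign and valuations.
The values of $\psi_i$ are integers prime to $\Pi$. For $p\notin\Pi$,
each $\psi_i$ vanishes on a line in $\F_p^2$, and $r<p$ lines do not
cover the plane. Apply Theorem~\ref{gtzthm} to a convex cone contained in
$\Omega_\infty$. Only $O(B)$ of the resulting points have
$w_0+Nw\notin\Omega_\infty$, or give a bounded or repeated prime.
\end{proof}

\section{The case where $A$ is not $2$-split}\label{silentsection}

In this section we find one twist of $A$ with minimal Selmer groups, and
then use Lemma~\ref{fourprimes} with primes that leave these groups
unchanged.

\begin{prop}\label{notorsion}
Theorem~\ref{mainthm} holds if $A(\Q)[2]=0$.
\end{prop}

\begin{proof}
By \cite[Theorem~1.7]{h10}, if an elliptic curve without rational
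$2$-torsion has even $2$-Selmer rank, then it has a twist with trivial
$2$-Selmer group. By Lemma~\ref{parity} and \eqref{cassels}, there is
thus a squarefree $d_0$ with $\Sel_2(A^{d_0})=0$. Let $\Sigma$ consist of
$2$, $\infty$, the primes of bad reduction for $A$, and the prime
divisors of $d_0$. Let $\cP$ be the set of primes $q\notin\Sigma$ whose
Frobenius has order $3$ on $A[2]$. This set has positive density.

For $q\in\cP$ we have $A(\Q_q)[2]=0$, and hence $H^1(\Q_q,A[2])=0$. If
$d$ is as in Lemma~\ref{fourprimes}, then $A^d$ and $A^{d_0}$ have the
same Kummer image at every place. Thus $\Sel_2(A^d)=0$.
\end{proof}

Now suppose that $A$ has a rational point of order two but is not
$2$-split. Write $A$ and its $2$-isogenous curve as
$$
A:\ y^2=x(x^2+ax+b),\qquad A':\ y^2=x(x^2-2ax+b'),\qquad b'=a^2-4b,
$$
with $a,b\in\Z$. Their $2$-division fields are $\Q(\sqrt{b'})$ and
$\Q(\sqrt b)$, so neither $b$ nor $b'$ is a square. Let $S$ consist of
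$\infty$ and the prime divisors of $2bb'$.

We recall descent by $2$-isogeny \cite[\S X.4]{silverman}. On the model
$y^2=x(x^2+adx+bd^2)$ of $A^d$, the abscissa defines a homomorphism
$A^d(\Q_v)\to\Q_v^\times/\Q_v^{\times2}$, with $(0,0)\mapsto b$. Let
$U_v(d)$ be its image, and define $U'_v(d)$ in the same way using $A'$.
Then
$$
b\in U_v(d),\qquad b'\in U'_v(d),\qquad U'_v(d)=U_v(d)^\perp.
$$
If $p\notin S$ and $d$ has even valuation at $p$, both groups equal the
unramified subgroup. For a twisting datum $\bd$, let $U(\bd)$ and
$U'(\bd)$ be the groups $H(L)$ and $H(L^\perp)$ for $L_v=U_v(d_v)$. For
$d\in\Q^\times$, write $U(d)$ and $U'(d)$ for the groups defined by these
conditions at all places. There is an exact sequence
\begin{equation}\label{isogenyseq}
0\longrightarrow\langle b'\rangle\longrightarrow U'(d)
\longrightarrow\Sel_2(A^d)\longrightarrow U(d).
\end{equation}

Let $p\notin S$, and let $d$ have odd valuation at $p$. If $b'$ is a
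square modulo $p$, then the $2$-torsion of $A^d$ gives a ramified element
of $U_p(d)$. The same holds for $b$ and $U'_p(d)$. Since the dimensions
of the two groups add up to $2$, we obtain the following table.
$$
\begin{array}{cc|ll}
{[b/p]}&{[b'/p]}&U_p(d)&U'_p(d)\\ \hline
0&0&\text{a ramified line}&\text{a ramified line}\\
0&1&0&\text{the whole group}\\
1&0&\text{the whole group}&0\\
1&1&\text{the unramified line}&\text{the unramified line}
\end{array}
$$
Call $p$ \emph{mixed} in the two middle cases and \emph{silent} in the
last case. At a silent prime the local conditions do not depend on $d$.
The silent primes have positive density.

\begin{lem}\label{minimalisogeny}
There is a squarefree integer $d_0$ with $U(d_0)=\langle b\rangle$ and
$U'(d_0)=\langle b'\rangle$.
\end{lem}

\begin{proof}
For a twisting datum $\bd$, put
$$
t(\bd)=\sum_{v\in\Sigma}(\dim U_v(d_v)-1),\qquad
\eta(\bd)=\sum_{v\in\Sigma}(bb',d_v)_v\in\F_2.
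$$
We first find $\bd$ such that
\begin{equation}\label{balanced}
t(\bd)=0,\quad \eta(\bd)=0,\quad
U(\bd)\cap\langle b,b'\rangle=\langle b\rangle,\quad
U'(\bd)\cap\langle b,b'\rangle=\langle b'\rangle.
\end{equation}
If $b,b'>0$, then the roots of $x^2+ax+b$ are real and have the same
sign. Hence $\dim U_\infty(d)$ is $0$ for one sign of $d$ and $1$ for the
other. Otherwise exactly one of $b,b'$ is negative, and $U_\infty(d)$
does not depend on $d$. In either case, changing $d_\infty$ changes
$t+\eta$ modulo $2$.

Suppose that $bb'$ is a square. Then $b,b'>0$, and only the condition
$t=0$ needs attention. Take $\Sigma=S$. For each finite $v\in S$, choose
$d_v$ so that $U_v(d_v)$ and $U'_v(d_v)$ are both nonzero. This is
automatic if $b\notin\Q_v^{\times2}$. If $b\in\Q_v^{\times2}$, then these
groups contain $d_v\alpha$ and $d_v\alpha'$, where $\alpha$ and $\alpha'$
are roots of the two quadratic factors, so we need only avoid two square
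classes. The odd primes now contribute $0$ to $t$, and the prime $2$
contributes $0$ or $1$. A suitable $d_\infty$ gives $t=0$.

Suppose that $bb'$ is not a square. Start with any datum containing one
mixed prime of each kind. The last two conditions in \eqref{balanced}
then hold by the table. Choose $d_\infty$ so that $t\equiv\eta\pmod2$.
Adjoining a mixed prime changes $\eta$ by $1$ and changes $t$ by $1$ or
$-1$, as we wish. Hence we can reach \eqref{balanced}.

By \eqref{gw}, the groups $U(\bd)$ and $U'(\bd)$ have the same dimension.
If it exceeds $1$, choose $c\in U(\bd)$ and $c'\in U'(\bd)$ outside
$\langle b,b'\rangle$. Adjoin a prime $p$ at which $b,b'$ are residues
and $c,c'$ are nonresidues. By reciprocity with $c'$, every element of
the new group $U$ is unramified at $p$. It is then trivial at $p$, by the
table. Thus the new group is a proper subgroup of $U(\bd)$, and the same
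argument applies to $U'$. Conditions \eqref{balanced} are preserved.
Repeating this, we reach $U(\bd)=\langle b\rangle$ and
$U'(\bd)=\langle b'\rangle$.

Finally, put $q=1$ if $\sum_{v\in\Sigma}(b,d_v)_v=1$. Otherwise let $q$
be a silent prime outside $\Sigma$. Choose a squarefree $d_0$ with square
class $d_v$ at all $v\in\Sigma$ that is a $\Sigma$-unit times $qq'$, for
one further prime $q'$. Hilbert reciprocity gives $[b/q']=1$ and
$[bb'/q']=0$. Thus $q'$ is silent, and $d_0$ defines the same local
conditions as $\bd$.
\end{proof}

\begin{prop}\label{onetorsion}
Theorem~\ref{mainthm} holds if $A(\Q)[2]\ne0$ and $A$ is not $2$-split.
\end{prop}

\begin{proof}
Apply Lemma~\ref{fourprimes} to the silent primes, with $d_0$ as in
Lemma~\ref{minimalisogeny} and with $\Sigma$ consisting of $S$ and the
prime divisors of $d_0$. For the resulting $d$ we have
$U(d)=\langle b\rangle$ and $U'(d)=\langle b'\rangle$. By
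\eqref{isogenyseq}, $\dim\Sel_2(A^d)\leq1$. Hence $s(A^d)=0$ by
\eqref{cassels}.
\end{proof}

\section{The case where both curves are $2$-split}\label{splitsection}

We now assume that $E$ and $A$ are not isogenous and that all their
$2$-torsion points are rational. We first construct a suitable twist for
which $E$ has a distinguished Selmer class. We then replace four of its
prime factors so that this class comes from a rational point.

\subsection{Choosing the Tate lattices}

Let $R$ be the $\Z_2$-subalgebra of $\End(V_2E)\times\End(V_2A)$
generated by the elements
$$
r_g=(g-1)/2\qquad(g\in G).
$$
The $R$-stable lattices in $V_2E$ are the Tate modules of curves
isogenous to $E$ with rational $2$-torsion, and likewise for $A$. If $c$
is a complex conjugation, then $e=(1+c)/2\in R$ is an idempotent of rank
one on both spaces.

\begin{lem}\label{lattices}
After replacing $E$ and $A$ by isogenous curves with rational
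$2$-torsion, there are an integer $k\geq0$ and generators $x$ of $eT_2E$
and $y$ of $eT_2A$ such that
$$
T_2E=Rx,\qquad Iy=2^kT_2A,\qquad\text{where } I=\{r\in R:rx=0\}.
$$
\end{lem}

\begin{proof}
Choose nonzero $x\in eV_2E$ and $y\in eV_2A$. Since $R$ preserves a
lattice in each space, $eRx=\Z_2x$ and $eRy=\Z_2y$. By Faltings' theorem
\cite{faltings}, $V_2E$ and $V_2A$ are irreducible and non-isomorphic
representations of $G$. Thus $Rx$ is a lattice. If $Iy=0$, then
$rx\mapsto ry$ defines a nonzero $G$-homomorphism $V_2E\to V_2A$, which
is impossible. Hence $Iy$ is also an $R$-stable lattice, and
$eIy=2^k\Z_2y$ for some $k\geq0$. Take the curves with Tate modules $Rx$
and $2^{-k}Iy$.
\end{proof}

Fix these curves, and use the notation of \S\ref{pointsubsection} for the
new curve $E$. Put
$$
M=A[2],\qquad M_1=E[2],\qquad
M_2=\begin{cases}0&\text{if }k=0,\\ R(1-e)M&\text{if }k\geq1,\end{cases}
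\qquad \M=M_1\oplus M_2,
$$
and let $\nu=\min\{k,1\}$. These are $R$-modules with trivial Galois
action. Since $r_{gg'}=r_g+r_{g'}+2r_gr_{g'}$, the action of $r_g$ on
them is additive in $g$.

If $k\geq1$, fix a $\Z_2$-linear map $h:T_2E\to T_2A$ lifting the
$R$-linear map
$$
T_2E\longrightarrow T_2A/2^kT_2A,\qquad rx\longmapsto ry.
$$
Write $\bar h\in\Hom_R(M_1,M)$ for its reduction, and define
$$
\kappa(g)=2^{-k}(r_gh-hr_g)\bmod2\ \in\Hom(M_1,M).
$$
The map $\kappa$ is additive in $g$. Since $g=1+2r_g$, the map $h$ is
$G$-equivariant modulo $2^{k+1}$.

\begin{lem}\label{homs}
The following hold.
\begin{enumerate}
\item We have $\dim\Hom_R(\M,M)=2\nu$.
\item If $N\subset M$ is an $R$-stable line, then $\Hom_R(\M,M/N)$ has
dimension $\nu$, and $\Hom_R(\M,M)$ surjects onto it.
\item If $k\geq1$, there is no $\phi\in\Hom(M_1,M)$ such that
$$
\langle\kappa(g)m_1,m_2\rangle
=\langle(r_g\phi-\phi r_g)m_1,m_2\rangle
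\qquad(g\in G,\ m_1\in M_1,\ m_2\in M_2).
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $M'$ be a quotient of the $R$-module $M$. A homomorphism
$M_1\to M'$ is determined by the image of $x$. This image lies in $eM'$,
which is spanned by the image of $y$. If $k=0$, then $Iy$ maps onto $M'$,
whereas $Ix=0$. Thus $\Hom_R(M_1,M')=0$. If $k\geq1$, then $\bar h$ shows
that $\Hom_R(M_1,M')\simeq eM'$. In the same way, the inclusion
$M_2\subseteq M$ shows that $\Hom_R(M_2,M')\simeq(1-e)M'$. Hence
$\Hom_R(\M,M')\simeq M'$, compatibly with quotient maps. This proves (i)
and (ii).

Suppose that $\phi$ is as in (iii). Lift it to
$\tilde\phi:T_2E\to T_2A$ and put $h'=h-2^k\tilde\phi$. The space
$M_2^\perp$ is zero if $M_2=M$, and equals $M_2$ otherwise. It is
therefore a proper $R$-submodule of $M$. Let $T'\subsetneq T_2A$ be its
inverse image. By assumption, $r_gh'-h'r_g$ has image in $2^kT'$ for
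every $g$, so $h'$ is $R$-linear modulo $2^kT'$. For $r\in I$ we obtain
$$
re\,h'(x)\equiv h'(rex)=0\pmod{2^kT'}.
$$
Since $k\geq1$, the element $eh'(x)\in y+2^k\Z_2y$ is a unit multiple of
$y$. Hence $Iy\subseteq2^kT'$, contrary to Lemma~\ref{lattices}.
\end{proof}

Let $S$ consist of $\infty,2,3,5,7$, the primes of bad reduction for $A$,
and the prime divisors of the $\theta_i-\theta_j$. Let $\Gamma$ be the
Galois group of the largest multiquadratic extension of $\Q$ unramified
outside $S$. The map $\kappa$ and the actions of $r_g$ on $M_1$ and $M$
factor through $\Gamma$. Let $\epsilon:\Gamma\to\F_2$ be the character of
$\Q(\sqrt{-1})$. The determinant on $A[4]$ is the cyclotomic character,
so $r_\sigma$ has trace $\epsilon(\sigma)$ on $M$. Equivalently,
\begin{equation}\label{trace}
\langle r_\sigma m,m'\rangle+\langle m,r_\sigma m'\rangle
=\epsilon(\sigma)\langle m,m'\rangle\qquad(m,m'\in M).
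\end{equation}

Let $p\notin S$ have Frobenius $\sigma_p\in\Gamma$, let $u$ be a
nonsquare unit of $\Q_p$, and let $d_p$ have odd valuation. For a
subquotient $N$ of the $R$-module $M_1\oplus M$, define
\begin{equation}\label{delta}
\delta_p:N\longrightarrow H^1(\Q_p,N),\qquad
\delta_p(m)=d_p\otimes m+u\otimes r_{\sigma_p}m.
\end{equation}
This map commutes with $R$-linear maps, and $\res_p\delta_p(m)=m$. If
$\chi:G_{\Q_p}\to\F_2$ is the character of $d_p$, then $g$ acts on
$A^{d_p}[4]$ as $1+2(\chi(g)+r_g)$. Hence $\delta_p(m)$ is the Kummer
class of the $2$-torsion point $m$. By Lemma~\ref{ramified}, the Kummer
images for $A^{d_p}$ and $E^{d_p}$ are $\delta_p(M)$ and $\delta_p(M_1)$.

\subsection{An obstruction to divisibility}

A point of $E^d$ imposes the following condition on the higher Selmer
groups of $A^d$.

\begin{lem}\label{obstruction}
Suppose that $k\geq1$. Let $d$ be squarefree, and let $P\in E^d(\Q)$ lie
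in $2^{k+1}E^d(\Q_v)$ for all $v\in S$. Let $z_1\in H^1(\Q,M_1)$ be its
Kummer class. If $c$ is in the image of
$\Sel_{2^{k+1}}(A^d)\to\Sel_2(A^d)$, then
$$
\sum_{p\mid d,\ p\notin S}
\langle\kappa(\sigma_p)\res_pz_1,\res_pc\rangle=0.
$$
\end{lem}

\begin{proof}
Identify the Tate modules of the twists with those of $E$ and $A$, with
$g$ acting by $(-1)^{\chi(g)}g$, where $\chi$ is the character of $d$.
Then $h$ induces a $G$-homomorphism $E^d[2^{k+1}]\to A^d[2^{k+1}]$. Let
$\xi\in H^1(\Q,A^d[2^{k+1}])$ be the image of the Kummer class of $P$,
and let $\tilde c\in\Sel_{2^{k+1}}(A^d)$ map to $c$. We apply reciprocity
to $\xi$ and $\tilde c$.

For $v\in S$, the class $\xi$ is locally trivial. At primes $p\notin S$
not dividing $d$, both classes are unramified. Suppose that $p\notin S$
divides $d$. By Lemma~\ref{ramified}, $P$ differs over $\Q_p$ from the
$2$-torsion point $m=\res_pz_1$ by an infinitely $2$-divisible point.
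Lift $m$ to $\tilde m\in T_2E$. The local Kummer class of $P$ is then
represented by
$$
g\longmapsto\tfrac12\bigl((-1)^{\chi(g)}g-1\bigr)\tilde m\bmod2^{k+1}.
$$
The same formula with $h(\tilde m)$ in place of $\tilde m$ represents the
Kummer class of $\bar h(m)\in A^d(\Q_p)$. Subtracting it from $\xi$
leaves the cocycle
$$
g\longmapsto(-1)^{\chi(g)}(hr_g-r_gh)\tilde m
\equiv2^k\kappa(g)m\pmod{2^{k+1}}.
$$
This is the image of the unramified class $g\mapsto\kappa(g)m$ under the
inclusion $A^d[2]\subseteq A^d[2^{k+1}]$. The Kummer class of $\bar h(m)$
pairs trivially with $\tilde c$, and the inclusion is adjoint to the map
sending $\tilde c$ to $c$. By \eqref{tame}, the local pairing at $p$ is
therefore $\langle\kappa(\sigma_p)m,\res_pc\rangle$.
\end{proof}

We next construct a pair of classes for which this sum is nonzero.

\begin{lem}\label{auxiliary}
There are distinct primes $p_1,\dots,p_n\notin S$, square classes
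$d_{p_i}$ of odd valuation, and a class
$$
z=(z_1,z_2)=\sum_{i=1}^np_i\otimes m_i\in H^1(\Q,\M)
$$
with the following properties, where $\sigma_i=\sigma_{p_i}$.
\begin{enumerate}
\item Every element of $\Gamma\times\M$ occurs among the pairs
$(\sigma_i,m_i)$.
\item The class $z$ is trivial at every $v\in S$ and equals
$\delta_{p_i}(m_i)$ at $p_i$.
\item We have $\sum_i\inv_{p_i}(d_{p_i}\cup z)=0$ in $\M$.
\item If $k\geq1$, then
$\sum_i\langle\kappa(\sigma_i)\res_{p_i}z_1,\res_{p_i}z_2\rangle=1$.
\end{enumerate}
\end{lem}

\begin{proof}
We first choose the list of pairs $(\sigma_i,m_i)$. Start with two copies
of every element of $\Gamma\times\M$. If $k\geq1$, view both sides of the
equation in Lemma~\ref{homs}(iii) as linear functionals on
$\Gamma\otimes M_1\otimes M_2$. As $\phi$ varies, the right-hand sides
form a subspace that does not contain the left-hand side. Hence there is
a tensor $\tau$ on which the left-hand side is $1$ and every right-hand
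side is $0$. Write $\tau$ as a sum of pure tensors. For each term
$\sigma\otimes m\otimes m'$, append the three pairs
$$
(\sigma,(m,m')),\qquad(\sigma,(m,0)),\qquad(\sigma,(0,m')).
$$
Any function of $(\sigma,(m,m'))$ that depends only on $(\sigma,m)$ and
vanishes at $m=0$ sums to zero over the list, and likewise with $m'$ in
place of $m$. A trilinear function sums to its value on $\tau$. In
particular, (i) and (iv) will hold, and
\begin{equation}\label{sumzero}
\sum_i\sigma_i\otimes m_i=0\quad\text{in }\Gamma\otimes\M.
\end{equation}

Put $\epsilon_i=\epsilon(\sigma_i)$. We claim that there is a matrix
$(\lambda_{ij})$ over $\F_2$ such that
\begin{equation}\label{matrix}
\lambda_{ij}+\lambda_{ji}=\epsilon_i\epsilon_j\quad(i\ne j),\qquad
\sum_j\lambda_{ij}m_j=r_{\sigma_i}m_i.
\end{equation}
For a linear form $f$ on $\M$, put $t_f=(f(m_i))_i\in\F_2^n$. By (i), the
map $f\mapsto t_f$ is injective; let $V$ be its image. Let $\omega$ be
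the alternating form
$\omega(t,t')=\sum_{i\ne j}\epsilon_i\epsilon_jt_it'_j$. We seek a
bilinear form $B$ on $\F_2^n$ with
$$
B(t,t')+B(t',t)=\omega(t,t'),\qquad
B(t,t_f)=\sum_it_if(r_{\sigma_i}m_i).
$$
It suffices to check that these conditions are compatible on $V\times V$.
Indeed, if $V'$ is a complement to $V$, they then determine $B$ on
$\F_2^n\times V$ and on $V\times V'$, and on $V'\times V'$ we may take
the strictly upper triangular part of $\omega$.

By \eqref{sumzero}, $\sum_i\epsilon_if(m_i)=0$. Compatibility therefore
means that, for all $f$ and $f'$,
$$
\sum_i\bigl(f(r_{\sigma_i}m_i)f'(m_i)+f(m_i)f'(r_{\sigma_i}m_i)
+\epsilon_if(m_i)f'(m_i)\bigr)=0.
$$
This holds by the construction of the list if $f$ and $f'$ both factor
through $M_1$, or both through $M_2$. By bilinearity and symmetry, it
remains to take $f$ on $M_1$ and $f'=\langle m_0,\cdot\,\rangle$ on
$M_2$, with $m_0\in M$. Put $\phi=f(\cdot)m_0$. By \eqref{trace}, the
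summand at $(\sigma,(m,m'))$ is
$\langle(r_\sigma\phi-\phi r_\sigma)m,m'\rangle$. The sum vanishes by the
choice of $\tau$. This proves the claim.

By Dirichlet's theorem and quadratic reciprocity, we can choose
successively primes $p_i$ with Frobenius $\sigma_i$ and with
$[p_j/p_i]=\lambda_{ij}$ for all $i\ne j$. Let $d_{p_i}$ be $p_i$ times a
unit with Legendre symbol $\lambda_{ii}$. At $p_i$ we then have
$$
z=d_{p_i}\otimes m_i+u\otimes\sum_j\lambda_{ij}m_j=\delta_{p_i}(m_i).
$$
For $v\in S$, the square class of a prime $p\notin S$ in $\Q_v$ is a
linear function of $\sigma_p$. Thus \eqref{sumzero} shows that $z$ is
trivial at $v$, proving (ii). Finally, the sum in (iii) equals
$\sum_i(\epsilon(\sigma_i)+r_{\sigma_i})m_i$, which also vanishes by
\eqref{sumzero}.
\end{proof}

\subsection{Reducing the Selmer group}

Fix the objects of Lemma~\ref{auxiliary}, and regard $z_2$ as an element
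of $H^1(\Q,M)$.

\begin{prop}\label{reduction}
There is a squarefree integer $d_0$, with square class $d_{p_i}$ at each
$p_i$, such that
$$
z_1\in\Sel_2(E^{d_0}),\qquad z_2\in\Sel_2(A^{d_0}),
$$
and $\dim\Sel_2(A^{d_0})$ is even and at most $2\nu+2$.
\end{prop}

\begin{proof}
For a twisting datum $\bd$, let $W_v\subseteq H^1(\Q_v,M)$ be the Kummer
image for $A^{d_v}$. Let $\Sel(\bd)$ be the group of classes in
$H^1(\Q,M)$ that lie in $W_v$ for $v\in\Sigma$ and are unramified
elsewhere. Suppose that $\bd'$ is obtained by adjoining $p$, and let
$J=\{c(\Frob_p):c\in\Sel(\bd)\}$. By \eqref{delta}, the classes in
$\Sel(\bd')$ unramified at $p$ are exactly the classes in $\Sel(\bd)$
trivial at $p$. Together with reciprocity and \eqref{tame}, this gives
\begin{equation}\label{adjoin}
\dim\Sel(\bd')=\dim\Sel(\bd)-\dim J+\dim\res_p\Sel(\bd'),\qquad
\res_p\Sel(\bd')\subseteq J^\perp.
\end{equation}

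We first choose $d_v$ for $v\in S$. Let $v$ be finite, let $N\subset M$
be a line, and let $m\in M\setminus N$. The Kummer classes of $m$ for
$A^{d_v}$ and for $A$ differ by $d_v\otimes m$. Hence
$W_v\subseteq H^1(\Q_v,N)$ for at most one square class $d_v$. There are
three lines and at least four square classes, so we can choose $d_v$ with
$W_v\not\subseteq H^1(\Q_v,N)$ for every $N$. Choose $d_\infty$ by
Lemma~\ref{parity}. Since $\dim W_v$ is $1$ at infinity, $3$ at the prime
$2$, and $2$ at odd primes, we have
\begin{equation}\label{tamagawa}
\sum_{v\in S}\bigl(\dim(W_v\cap H^1(\Q_v,N))-1\bigr)\leq1
\qquad\text{for every line }N.
\end{equation}

Call a datum \emph{admissible} if it is obtained from these $d_v$ and the
$d_{p_i}$ by adjoining primes at which $z$ is trivial. Let $G_z$ be the
kernel of $z:G\to\M$. This homomorphism is surjective by
Lemma~\ref{auxiliary}(i). Thus, if $M'$ is a quotient of the $R$-module
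$M$, the classes in $H^1(\Q,M')$ that vanish on $G_z$ are the classes
$\phi\circ z$ with $\phi\in\Hom(\M,M')$. By \eqref{delta} and
Lemma~\ref{auxiliary}(i),(ii),
\begin{equation}\label{linear}
\phi\circ z\in\delta_{p_i}(M')\text{ for every }i
\quad\Longleftrightarrow\quad\phi\text{ is $R$-linear}.
\end{equation}
Hence, for admissible $\bd$, the kernel of restriction of $\Sel(\bd)$ to
$G_z$ is
$$
\Phi=\{\phi\circ z:\phi\in\Hom_R(\M,M)\}.
$$
This group contains $z_2$ and has dimension $2\nu$.

Choose an admissible $\bd$ for which $\rho=\dim\Sel(\bd)/\Phi$ is
minimal. We claim that $\rho\leq1$. Suppose that $\rho\geq2$.

If the values $c(\sigma)$, for $c\in\Sel(\bd)$, spanned $M$ for some
$\sigma\in G_z$, then the Chebotarev density theorem and \eqref{adjoin}
would give an admissible datum with smaller $\rho$. Thus
\begin{equation}\label{dependent}
\langle c(\sigma),c'(\sigma)\rangle=0
\qquad(c,c'\in\Sel(\bd),\ \sigma\in G_z).
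\end{equation}
Suppose that $c(G_z)=M$ for some $c$. If $c(\sigma)$ and $c(\sigma')$
form a basis, then \eqref{dependent} at $\sigma$, $\sigma'$, and
$\sigma\sigma'$ shows that $c'$ is the same multiple of $c$ at $\sigma$
and at $\sigma'$. It follows that every $c'$ is a multiple of $c$ on
$G_z$, contrary to $\rho\geq2$. Hence $c(G_z)$ is a line for every
$c\notin\Phi$. Any two nonzero homomorphisms on $G_z$ are simultaneously
nonzero at some element, so \eqref{dependent} shows that this line does
not depend on $c$. Call it $N$, and let $m$ be its generator.

Fix $c\in\Sel(\bd)\setminus\Phi$. Let $f\in H^1(\Q,M/N)$ be a class, to
be specified below, that is nonzero on $G_z$. Adjoin a prime $p$ at which
$z$ is trivial and at which $c$ and $f$ are unramified and nontrivial.
Call the new datum $\bd'$. In \eqref{adjoin} we have $J=N=J^\perp$. By
minimality, $\dim\Sel(\bd')=\dim\Sel(\bd)$, and there is
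$c'\in\Sel(\bd')$ with $\res_pc'=m$. The preceding paragraph applies to
$\bd'$ as well. It gives the same line $N$, because
$(\Sel(\bd)\cap\Sel(\bd'))/\Phi$ has dimension $\rho-1\geq1$. Therefore
\begin{equation}\label{sameline}
c'(G_z)\subseteq N.
\end{equation}
We choose $f$ so that this is impossible.

Suppose first that $N$ is not $R$-stable, and put $f(g)=r_gm\bmod N$.
This class is nonzero and unramified outside $S$. It is nonzero on $G_z$,
since every nonzero class vanishing on $G_z$ is ramified at some $p_i$.
At $p$ we have $c'=\delta_p(m)$, whose reduction modulo $N$ is the
nontrivial class $f$. As $G_z$ contains the decomposition groups at $p$,
this contradicts \eqref{sameline}.

Suppose next that $N$ is $R$-stable. By \eqref{linear} and
Lemma~\ref{homs}(ii), every class in $\Sel(\bd)$ or $\Sel(\bd')$ is
congruent modulo $\Phi$ to a class with values in $N$. Put
$L_v=W_v\cap H^1(\Q_v,N)$ for $v\in\Sigma$. The group
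$\Phi\cap H^1(\Q,N)$ has dimension $\nu$ by Lemma~\ref{homs}, so
$$
\dim H(L)=\rho+\nu.
$$
Since $W_v$ is its own annihilator, $L_v^\perp$ is the image of $W_v$ in
$H^1(\Q_v,M/N)$. For $v\in\Sigma\setminus S$ we have $L_v=\delta_v(N)$,
of dimension $1$. Hence \eqref{gw} and \eqref{tamagawa} give
$$
\dim H(L^\perp)\geq\rho+\nu-1>\nu.
$$
By \eqref{linear} and Lemma~\ref{homs}(ii), the classes in $H(L^\perp)$
that vanish on $G_z$ form a space of dimension at most $\nu$. We may thus
take $f\in H(L^\perp)$. After changing $c'$ by an element of $\Phi$, we
may assume that $c'$ has values in $N$; its residue at $p$ is still $m$.
The local pairing of $c'$ and $f$ is then nonzero at $p$ and zero at all
other places. This contradicts reciprocity and proves the claim.

Thus $\dim\Sel(\bd)\leq2\nu+1$. Choose a squarefree $d_0$ with square
class $d_v$ at all $v\in\Sigma$ and with exactly one prime factor $p_*$
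outside $\Sigma$. By reciprocity for $d_0\cup z$ and
Lemma~\ref{auxiliary}(iii), the class $z$ is trivial at $p_*$. Hence
$z_1$ and $z_2$ satisfy the local conditions for $E^{d_0}$ and $A^{d_0}$
at every place. By \eqref{adjoin}, $\dim\Sel_2(A^{d_0})\leq2\nu+3$. This
dimension is even by \eqref{cassels} and the choice of $d_\infty$.
\end{proof}

\subsection{From a Selmer class to a rational point}

\begin{prop}\label{splitcase}
Theorem~\ref{mainthm} holds if $A$ is $2$-split.
\end{prop}

\begin{proof}
Let $d_0$ be as in Proposition~\ref{reduction}. For $j=1,2,3$, let $n_j$
be the product of the primes $p_i$ with $\res_{p_i}z_1=T_j$, and put
$n_0=d_0/(n_1n_2n_3)$. Then
$$
z_1=\sum_{j=1}^3n_j\otimes T_j.
$$
By Lemma~\ref{auxiliary}(i), for $0\leq j\leq3$ there is a prime $w_j$
among the $p_i$ with trivial Frobenius in $\Gamma$ and with
$\res_{w_j}z_1=T_j$. Thus $w_j\mid n_j$. Let $\Sigma'$ consist of $S$ and
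all prime divisors of $d_0$ other than the $w_j$.

For each $v\in\Sigma'$ we choose a nonempty open set
$\Omega_v\subseteq\Q_v^2$ on which
\begin{equation}\label{localclasses}
\ell_j(X,Y)\in n_j\Q_v^{\times2}\qquad(0\leq j\leq3).
\end{equation}
Suppose that $v\notin S$. The class $z_1$ comes from a point of
$E^{d_0}(\Q_v)$, which we may take not to be $2$-torsion. Write its
abscissa on $d_0y^2=\prod_j(x-\theta_j)$ as $X/Y$. Then $D(X,Y)$ has the
square class of $d_0$. By Lemma~\ref{point}, the ratios $\ell_j/n_j$ for
$j=1,2,3$ have a common square class, and hence so do all four. Scaling
$(X,Y)$ gives \eqref{localclasses}, which is an open condition.

Suppose that $v\in S$ is finite. Since $z_1$ is trivial at $v$, the
integers $n_1,n_2,n_3$ have the same square class there. Take a small
neighborhood of $(n_1,n_0t^2)$, where $t\ne0$ is small. Then $P(X,Y)$ is
close to the origin, and we may assume that
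\begin{equation}\label{divisible}
P(X,Y)\in2^{k+1}E^D(\Q_v).
\end{equation}
For $v=\infty$, take the cone defined by $n_0Y>0$ and $X>C|Y|$, with $C$
large. The point then lies on the identity component, so
\eqref{divisible} holds again. Shrink the sets at finite places so that
they are compact and each $\ell_j$ has constant valuation on them. Let
$c_j$ be the $\Sigma'$-unit with the sign and valuations of $\ell_j$. By
\eqref{localclasses}, $c_j$ and $n_j/w_j$ agree modulo $\Q^{\times2}$.

Choose a large prime $\lambda\equiv1\pmod8$ so close to $1$ at the finite
places of $\Sigma'$ that $(X,Y)\mapsto(\lambda X,Y)$ maps each $\Omega_v$
into itself. The seven forms
$$
Y,\qquad X-\theta_jY,\qquad\lambda X-\theta_jY\qquad(j=1,2,3)
$$
are primitive and pairwise independent. Let
$\Omega_\lambda\subseteq\Z_\lambda^2$ be the set on which they are all
units and $Y/c_0$ is a nonresidue. Lemma~\ref{linearprimes} gives
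$(X,Y)$ and distinct large primes $q_0,\dots,q_3,q'_1,q'_2,q'_3$ with
$$
\ell_j(X,Y)=c_jq_j\quad(0\leq j\leq3),\qquad
\ell_j(\lambda X,Y)=c_jq'_j\quad(1\leq j\leq3).
$$
We have $q'_1\equiv\lambda q_1\pmod{q_0}$ and
$[\lambda/q_0]=[q_0/\lambda]=1$. Replacing $X$ by $\lambda X$ if
necessary, we may therefore assume that
\begin{equation}\label{onebit}
[q_1/q_0]=[w_1/w_0].
\end{equation}
Let $d$ be the squarefree part of $D(X,Y)$, and put $P=P(X,Y)$.

By \eqref{localclasses}, the primes $q_j$ and $w_j$ have the same square
class at every $v\in\Sigma'$. By Hilbert reciprocity, every
$\Sigma'$-unit has the same Legendre symbol at $q_j$ and at $w_j$. In
particular, $q_j$ has trivial Frobenius in $\Gamma$. We claim that
$$
\Delta_{ij}:=[q_j/q_i]+[w_j/w_i]=0\qquad(i\ne j).
$$
At $w_i$ we have $z_1=d_0\otimes T_i$ by \eqref{delta}, that is,
$\sum_{j\ne i}n_j\otimes(T_j+T_i)=0$. The three vectors $T_j+T_i$ are the
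nonzero elements of $M_1$. Hence the three integers $n_j$, $j\ne i$, have
the same Legendre symbol at $w_i$. The same argument for the Kummer class
of $P$ shows that the three numbers $c_jq_j$, $j\ne i$, have the same
symbol at $q_i$. Thus $\Delta_{ij}$ does not depend on $j$. It is
symmetric, since all eight primes are $1$ modulo $4$. It is therefore
constant, and \eqref{onebit} proves the claim.

Consider the substitution $w_j\mapsto q_j$ on square classes, fixing the
$\Sigma'$-units. It preserves localizations at $\Sigma'$. It also carries
localization at $w_j$ to localization at $q_j$, under the isomorphism of
local square class groups that preserves units and sends $w_j$ to $q_j$.
It sends $d_0$ to $d$, and hence sends the Kummer image $d_0\otimes M$ at
$w_j$ to the Kummer image $d\otimes M$ at $q_j$. It therefore induces an
isomorphism
$$
\Sel_2(A^{d_0})\xrightarrow{\ \sim\ }\Sel_2(A^d).
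$$
By Lemma~\ref{point}, the substitution sends $z_1$ to the Kummer class of
$P$. Let $c\in\Sel_2(A^d)$ be the image of $z_2$.

If $k=0$, then $\dim\Sel_2(A^d)\leq2$, so $s(A^d)=0$ by \eqref{cassels}.
Suppose that $k\geq1$. The substitution preserves residues and Frobenius
elements in $\Gamma$. By Lemma~\ref{auxiliary}(iv), the sum in
Lemma~\ref{obstruction} for $P$ and $c$ is $1$. In view of
\eqref{divisible}, that lemma shows that $c$ is not in the image of
$\Sel_{2^{k+1}}(A^d)$. This image has dimension at least $2+s(A^d)$, so
$$
2+s(A^d)<\dim\Sel_2(A^d)\leq4.
$$
Since $\dim\Sel_2(A^d)$ is even, so is $s(A^d)$. Hence $s(A^d)=0$.

The primes $q_j$ can be taken arbitrarily large. We thus obtain
infinitely many $d$, and Lemma~\ref{point} shows that $P$ has infinite
order for all but finitely many of them.
\end{proof}

We now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{mainthm}]
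Propositions~\ref{notorsion}, \ref{onetorsion}, and~\ref{splitcase} cover
all curves $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm,criterion}]
Clearly (i) implies (ii) and (iii). By Theorem~\ref{mainthm}, (iii)
implies (i). Suppose that (ii) holds. By \eqref{ranksum},
$$
\rank A^d(\Q)-\rank E^d(\Q)=\rank E(\Q)-\rank A(\Q)
$$
for all but finitely many squarefree $d$. The curve $E$ has infinitely
many twists of rank zero, as one sees by applying Theorem~\ref{mainthm}
with $E$ as the second curve and any $2$-split curve not isogenous to $E$
as the first. Hence the right-hand side is nonnegative, and (iii)
follows.
\end{proof}

\section{An application to central $L$-values}\label{Lsection}

Since Theorem~\ref{mainthm} controls the Selmer group of $A^d$, it has an
analytic counterpart.

\begin{prop}
Let $E$ and $A$ be non-isogenous elliptic curves over $\Q$, with $E$
$2$-split. There are infinitely many squarefree $d$ such that
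$$
L(E^d,1)=0,\qquad L(A^d,1)\ne0.
$$
If $E^d$ and $A^d$ have the same root number for every $d$, then
$L(E^d,s)$ vanishes to order at least two at $s=1$ for these $d$.
\end{prop}

\begin{proof}
Take $d$ as in Theorem~\ref{mainthm}. By modularity and Kolyvagin's
theorem \cite{kolyvagin}, an elliptic curve over $\Q$ with nonzero
central value has rank zero. Thus $L(E^d,1)=0$. The rank-zero
$2$-converse theorem \cite{bt,openai} states that an elliptic curve over
$\Q$ with finite $2^\infty$-Selmer group has nonzero central value. Thus
$L(A^d,1)\ne0$, and $A^d$ has root number $1$. Under the last hypothesis,
the order of vanishing of $L(E^d,s)$ is therefore even and positive.
\end{proof}

\end{document}
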